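\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\gp}[1]{{\left\langle #1 \right\rangle}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}

\def\CT{{\mathcal T}}
\def\CI{{\mathcal I}}
\def\CJ{{\mathcal J}}
\def\mO{{\mathsf O}}
\def\mE{{\mathsf E}}

\title[Period growth of the Grigorchuk group]{The period growth of the Grigorchuk group has exponent $1.1722\ldots$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that the largest order of an element of length at most $n$ in the first Grigorchuk group is $n^{\delta+o(1)}$, where $\delta=3/\log_2\rho=1.1722\ldots$ and $\rho$ is the positive root of $8t^3-45t^2-12t-4$. This closes the gap between the exponents $1/2$ and $3/2$ left open in \cite{BS}.
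\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about orders of elements in the first Grigorchuk group $\Gamma$. The group was introduced in \cite{Grig80} as a solution of the general Burnside problem: it is finitely generated and infinite, and each of its elements has order a power of $2$. Soon afterwards it became the first example of a group of intermediate growth \cite{Grig84}. Accounts of the theory that has grown around $\Gamma$ can be found in \cite{Harpe,BGS,Grig05}.

Each of these two properties leads to a quantitative problem. The first problem is to find the exponent of the volume growth of $\Gamma$. It was solved by Erschler and Zheng \cite{EZ}, who showed that the exponent $0.7674\ldots$ in Bartholdi's upper bound \cite{Bar98} is sharp. The second is to find the exponent of the {\em period growth}, or torsion growth,
$$p(n)=\max\{\ord(g) \mid g\in\Gamma,\ |g|\le n\},$$
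where $|g|$ is the word length. A polynomial upper bound on $p(n)$ goes back to Grigorchuk. In 2001 Bartholdi and \v{S}uni\'c \cite{BS} proved that
$$C^{-1}n^{1/2}\le p(n)\le Cn^{3/2};$$
the lower bound comes from a construction of Lysenok. Period growth has since been studied for other groups (see \cite{Pet,BBIP}), but to our knowledge these estimates have remained the best ones for $\Gamma$. They do not tell whether $\log p(n)/\log n$ converges, nor whether the order of an element can be much larger than its length.

We show that $\log p(n)/\log n$ converges and we compute the limit. Let $\rho=5.8938\ldots$ be the positive root of $8t^3-45t^2-12t-4$ and let $\delta=3/\log_2\rho=1.1722\ldots$. By Theorem \ref{th:main}, there is a constant $C$ such that
$$n^{\delta}e^{-C\sqrt{\log n}}\le p(n)\le 170\,n^{\delta}\qquad (n\ge2).$$

Our starting point is the method by which Lysenok, Myasnikov and Ushakov \cite{LMU} solved the conjugacy problem in $\Gamma$ in polynomial time. They follow a word down a branching process, in which it is replaced either by its two sections or by their product. A weighted length, taken from \cite{Bar98}, controls the depth of the process, and cosets of the branching subgroup $K$ allow one to climb back. The same process computes the order of an element, which doubles each time a product is taken. We need to bound the number of these doubling steps, and for this we let the weights change along the branch. Weights depending on the level of the tree were used for volume growth in \cite{MP,BE14}; ours depend on the sequence of steps that the word has undergone. The restrictions on this sequence already account for the exponent $3/2$ of \cite{BS}. With the weights they single out one optimal cycle of five steps, which multiplies the order by $8$ and the length by $\rho$.

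The lower bound is the harder part, since one has to climb along this cycle with almost no loss. To multiply the order of an element by $8^j$ we cut it into $8^j$ pieces and place the pieces at $8^j$ vertices of the tree. If the pieces are equal, this is done at the optimal cost by a composition of Lysenok's substitution $\sigma$ \cite{Lys} and the substitution $\zeta$ of Bartholdi and Erschler \cite{BE12}, which is also central in \cite{EZ}. Our pieces are not equal. We write them in a generating set that consists of a few long conjugates $u^{-1}xu$ of the standard generators. The long word $u$ is placed at all the vertices at once, and only the letter $x$ is placed vertex by vertex; where $x$ is left out, the long words cancel. The generating set is chosen so that the result is again a short word in it, and the construction can be repeated.

The two bounds differ by a subpolynomial factor, and we do not know whether $p(n)/n^\delta$ is bounded away from zero. The proofs use only the basic facts about $\Gamma$ listed in Section \ref{se:group}.

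\section{Preliminaries on the Grigorchuk group}

In this section we fix notation and prove the algebraic lemmas needed later. The letters $C,C_1,C_2,\ldots$ stand for absolute constants, and the value of $C$ may change from line to line.

\subsection{The group $\Gamma$ and the subgroups $B$ and $K$}\label{se:group}

Let $\CT$ be the rooted binary tree with vertex set $\{0,1\}^\ast$. Automorphisms act on the right, and $g^h=h^{-1}gh$. If $g\in\Aut(\CT)$ fixes a vertex $v$, then it induces an automorphism of the subtree below $v$. We regard it as an element of $\Aut(\CT)$ and call it the {\em section} of $g$ at $v$. We say that $g$ is {\em supported below $v$} if it fixes $v$ and all vertices outside that subtree.

We write $g=(g_0,g_1)$ if $g$ fixes the vertices $0$ and $1$ and has sections $g_0$ and $g_1$ there. Let $a$ be the automorphism that changes the first letter of every nonempty word. Then $(g_0,g_1)^a=(g_1,g_0)$. The group $\Gamma$ is generated by $a$ and
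$$b=(a,c),\qquad c=(a,d),\qquad d=(1,b).$$
These four elements are involutions, and $V=\{1,b,c,d\}$ is a Klein four-group. By $|g|$ we denote the length of $g$ in the generators $a,b,c,d$.

Let $\theta$ be the automorphism $b\mapsto c\mapsto d\mapsto b$ of $V$, and let $\chi:V\to\gp{a}$ be the homomorphism with $\chi(b)=\chi(c)=a$ and $\chi(d)=1$. Then
\begin{equation}\label{eq:split}
v=(\chi(v),\theta(v)),\qquad ava=(\theta(v),\chi(v))\qquad (v\in V).
\end{equation}
The elements \eqref{eq:split} generate the stabilizer $St_\Gamma(1)$ of the first level. We shall often use the equalities
\begin{equation}\label{eq:examples}
ada=(b,1),\qquad abab=(ca,ac),\qquad acac=(da,ad),\qquad adad=(b,b).
\end{equation}

Let $B$ and $K$ be the normal closures in $\Gamma$ of $b$ and of $abab$. The following facts are proved in \cite[Chapter VIII]{Harpe}.
\begin{itemize}
\item[(G1)] $\Gamma$ is an infinite $2$-group, and $\Gamma/[\Gamma,\Gamma]$ is naturally isomorphic to $\gp{a}\times V$.
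\item[(G2)] The subgroup $D=\gp{a,d}$ is dihedral of order $8$ and maps isomorphically onto $\Gamma/B$.
\item[(G3)] $1\ne K\le B\cap[\Gamma,\Gamma]$, and $(k,k')\in K$ for all $k,k'\in K$.
\end{itemize}
By the definition of $K$, the element $b$ is central modulo $K$. Since $c=bd$ and $(ad)^4=1$, it follows that $(ac)^4\in K$. By (G3), for every vertex $v$ the group $K$ contains a nontrivial element supported below $v$. Such an element does not commute with an automorphism that moves $v$, so the centralizer of $K$ in $\Aut(\CT)$ is trivial.

Let $\vartheta:\Gamma\to D$ be the projection $\Gamma\to\Gamma/B\simeq D$ followed by the automorphism of $D$ that exchanges $a$ and $d$. Thus $\vartheta(a)=d$, $\vartheta(b)=1$ and $\vartheta(c)=\vartheta(d)=a$.

\subsection{Even and odd elements}

Call $g\in\Gamma$ {\em even} if $g\in St_\Gamma(1)$ and {\em odd} otherwise. The {\em type} of $g$ is the $V$-component of its image in $\gp{a}\times V$. Conjugate elements have the same parity and the same type. By (G1), the order of an even element $(g_0,g_1)$ is the larger of $\ord(g_0)$ and $\ord(g_1)$.

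\begin{lemma}\label{le:odd}
Let $g$ be an odd element and let $h$ be the section of $g^2$ at the vertex $0$. Then the following hold:
\begin{itemize}
\item[1)] $\ord(g)=2\ord(h)$.
\item[2)] If $g$ has type $b$ or $c$, then $h$ is odd and has type $c$ or $d$, respectively.
\item[3)] If $g$ has type $d$ or $1$, then $h\in B$ and $h$ has type $b$ or $1$, respectively.
\end{itemize}
\end{lemma}

\begin{proof}
Write $g=(g_0,g_1)a$. Then $g^2=(g_0g_1,g_1g_0)$ and $h=g_0g_1$. The two sections of $g^2$ are conjugate and the order of $g$ is even, which gives 1).

The map $(g_0,g_1)\mapsto g_0g_1[\Gamma,\Gamma]$ is a homomorphism on $St_\Gamma(1)$, and it sends both $v$ and $ava$ to $\chi(v)\theta(v)$. So if $g$ has type $v$, then the image of $h$ in $\gp a\times V$ is $\chi(v)\theta(v)$. To finish the proof of 2) and 3) it remains to show that $h\in B$ whenever $h$ is even.

We have $g_0\equiv\vartheta(g_1)$ modulo $B$, because this holds for the generators \eqref{eq:split}. Let $w$ be an alternating word in $a,d$ that equals $g_1$ modulo $B$. Then $h\equiv\vartheta(w)w$ modulo $B$. The number of letters $a$ in $\vartheta(w)w$ equals the length of $w$. So if $h$ is even, then $w$ is a power of $ad$, and $\vartheta(w)=w^{-1}$.
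\end{proof}

\begin{lemma}\label{le:B}
Let $g=(g_0,g_1)\in B$ and suppose that the section $g_i$ is odd. If $g$ has type $b$, then $g_i$ has type $1$. If $g$ has type $1$, then $g_i$ has type $c$.
\end{lemma}

\begin{proof}
Write $g$ as a product of conjugates of $b$. The section of each factor at the vertex $i$ is conjugate in $\Gamma$ to $a$ or to $c$. Suppose that the first case occurs $r$ times and the second $s$ times. Then $r$ is odd, $g_i$ has type $c^s$, and $g$ has type $b^{r+s}$.
\end{proof}

\subsection{Two endomorphisms}

Let $\tau=(a,1)\in\Aut(\CT)$, and let $\varepsilon:\Gamma\to\mathbb Z/2$ be the homomorphism with $\varepsilon(a)=\varepsilon(c)=\varepsilon(d)=1$ and $\varepsilon(b)=0$. For $g\in\Gamma$ put
$$\sigma(g)=(\vartheta(g),g),\qquad \zeta(g)=\tau\,(g,g)\,a^{\varepsilon(g)}\,\tau .$$
Both maps are homomorphisms from $\Gamma$ to $\Aut(\CT)$; for $\zeta$ this holds because $\tau^2=1$ and $a$ commutes with $(g,g)$. If $\varepsilon(g)=1$, then $\zeta(g)=(ag,ga)a$. Comparing with \eqref{eq:split} we find
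\begin{equation}\label{eq:endo}
\begin{array}{llll}
\sigma(a)=aca,\quad&\sigma(b)=d,&\sigma(c)=b,&\sigma(d)=c,\\
\zeta(a)=a,&\zeta(b)=badac,\quad&\zeta(c)=bab,\quad&\zeta(d)=cac.
\end{array}
\end{equation}
Hence $\sigma$ and $\zeta$ are endomorphisms of $\Gamma$. They are the substitutions of \cite{Lys} and \cite{BE12}. Maps are composed from right to left, and we put
$$\Phi=\sigma\zeta\sigma\zeta\zeta .$$

By (G3) there are two injective endomorphisms of $K$ given by
\begin{equation}\label{eq:sigma01}
\sigma_1(k)=(1,k)=\sigma(k),\qquad \sigma_0(k)=(k^a,1)=\sigma(k)^{ac}.
\end{equation}
Since $\sigma_1(k)=\tau(1,k)\tau$ and $\sigma_0(k)=\tau(k,1)\tau$, for all $k\in K$, $u\in\Gamma$ and $i\in\mathbb Z/2$ we have
\begin{equation}\label{eq:equivariant}
\sigma_1(k)^{\sigma(u)}=\sigma_1(k^u),\qquad \sigma_i(k)^{\zeta(u)}=\sigma_{i+\varepsilon(u)}(k^u).
\end{equation}

\begin{lemma}\label{le:kx}
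For every $x\in\{a,b,c,d\}$ there is an element $k_x\in K$ that fixes the vertex $111$ and has section $x$ there.
\end{lemma}

\begin{proof}
By \eqref{eq:examples}, the elements $y=\sigma(abab)$ and $z=(ab)^4$ of $K$ fix the vertex $11$ and have sections $ac$ and $ad$ there. So the sections of $yz^{-1}$, $z^2$ and $z^{-1}y$ at $11$ are $aba$, $adad$ and $b$. Their sections at $111$ are $a$, $b$ and $c$. We take these three elements as $k_a,k_b,k_c$ and put $k_d=k_bk_c$.
\end{proof}

\section{Splittings and norms}

In this section we describe how weighted lengths behave under splitting, and we choose the weights.

A word is {\em short} if it has at most one letter. A {\em necklace} is a word
$$w=av_1\,av_2\cdots av_n,\qquad n\ge1,\quad v_i\in\{b,c,d\}.$$
We say that $w$ has $n$ {\em pairs}; it represents an even element exactly when $n$ is even. Every word in $a,b,c,d$ can be brought to a short word or a necklace by the following moves: permute the word cyclically, delete two equal adjacent letters, or replace two distinct adjacent letters from $\{b,c,d\}$ by the third one. We call the result a {\em cyclic reduction} of the word. It represents a conjugate of the original element.

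If $n$ is even, then by \eqref{eq:split} the two sections of $w$ are
$$\theta(v_1)\chi(v_2)\cdots\theta(v_{n-1})\chi(v_n)\quad\mbox{and}\quad\chi(v_1)\theta(v_2)\cdots\chi(v_{n-1})\theta(v_n).$$
Their cyclic reductions are the {\em children} of $w$. If $n$ is odd, then the section of $w^2$ at the vertex $0$ is
\begin{equation}\label{eq:oddchild}
\theta(v_1)\chi(v_2)\cdots\theta(v_n)\,\chi(v_1)\theta(v_2)\cdots\chi(v_n),
\end{equation}
and its cyclic reduction is the only {\em child} of $w$.

For a vector $x=(x_b,x_c,x_d)$ of positive numbers define the {\em norm} of the necklace $w$ by
$$\|w\|_x=x_{v_1}+\cdots+x_{v_n}.$$
We call $x$ {\em admissible} if each of its coordinates is at most the sum of the other two. Put
\begin{align*}
\mO x&=\left(\tfrac12(x_b+x_c+x_d),\ x_b,\ x_c\right),\\
\mE x&=(x_d+\mu,\ x_b+\mu,\ x_c+\mu),\qquad\mbox{where } \mu=\min\{x_b,x_c\}.
\end{align*}
Vectors are compared coordinatewise. The maps $\mO$ and $\mE$ are monotone, commute with multiplication by positive scalars, and take admissible vectors to admissible vectors.

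\begin{lemma}\label{le:norm}
Let $x$ be admissible, and let a necklace $w'$ be a child of a necklace $w$. Then the following hold:
\begin{itemize}
\item[1)] If $w$ is odd, then $\|w'\|_{\mO x}\le\|w\|_x$.
\item[2)] If $w$ is even, then $\|w'\|_{\mE x}\le\|w\|_x$.
\end{itemize}
\end{lemma}

\begin{proof}
Give the letters nonnegative weights $\gamma_a,\gamma_b,\gamma_c,\gamma_d$ such that the last three satisfy the triangle inequalities. Then cyclic reduction does not increase the total weight of a word. The total weight of a necklace is its norm for the vector $x'=(\gamma_a+\gamma_b,\gamma_a+\gamma_c,\gamma_a+\gamma_d)$.

To prove 1) take
$$\gamma_a=\tfrac12(x_b+x_c-x_d),\qquad\gamma_b=x_d,\qquad\gamma_c=x_b-\gamma_a,\qquad\gamma_d=x_c-\gamma_a.$$
These numbers are nonnegative because $x$ is admissible. Moreover, $\gamma_b=\gamma_c+\gamma_d$ and $x'=\mO x$. For each $v\in\{b,c,d\}$ the weights of $\theta(v)$ and $\chi(v)$ add up to $x_v$. So the word \eqref{eq:oddchild} has weight $\|w\|_x$.

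To prove 2) take $\gamma_a=\min\{x_b,x_c\}$ and $\gamma_{\theta(v)}=x_v$. Then $x'=\mE x$, and each of $\theta(v)$, $\chi(v)$ has weight at most $x_v$. So each section of $w$ has weight at most $\|w\|_x$.
\end{proof}

On vectors with $x_c\le x_b$ the map $\mE$ agrees with the linear map $\mE_0x=(x_c+x_d,x_b+x_c,2x_c)$. The composition $\mO^2\mE_0\mO\mE_0$ acts on column vectors by the matrix
$$\frac18\begin{pmatrix}9&34&19\\6&28&18\\8&16&8\end{pmatrix},$$
whose characteristic polynomial is $\frac18(8t^3-45t^2-12t-4)$. This polynomial has exactly one positive root $\rho\approx5.893894$. For the rest of the paper we put
$$\kappa=\rho^{1/3}\approx1.806345,\qquad\Lambda=8\rho\approx47.15,\qquad\delta=\frac{3}{\log_2\rho}\approx1.17223,$$
so that $\kappa^\delta=2$ and $\rho^\delta=8$. Let $\xi$ be the eigenvector for $\rho$ given by
$$\xi_d=1,\qquad \xi_c=\frac{3\rho+6}{4\rho-8},\qquad\xi_b=\rho-1-2\xi_c,$$
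and let $\eta=\kappa^{-1}\mO\mE\xi$. With an error of less than $0.001$ in each coordinate,
\begin{equation}\label{eq:values}
\begin{array}{rclrcl}
\xi&\approx&(1.853,\ 1.520,\ 1.000),\qquad&\eta&\approx&(2.473,\ 1.395,\ 1.868),\\
\mE\xi&\approx&(2.520,\ 3.373,\ 3.041),&\mE\eta&\approx&(3.263,\ 3.868,\ 2.791),\\
\mE^2\xi&\approx&(5.561,\ 5.041,\ 5.894),&\mE^2\eta&\approx&(6.054,\ 6.526,\ 7.131).
\end{array}
\end{equation}
In particular, $\xi$ and $\eta$ are admissible, $\xi_c<\xi_b$ and $\eta_c<\eta_b$.

\begin{lemma}\label{le:weights}
The following hold:
\begin{itemize}
\item[1)] $\mO\mE\xi=\kappa\eta$ and $\mO^2\mE\eta=\kappa^2\xi$.
\item[2)] If $x\in\{\xi,\eta\}$ and $e\ge2$, then $\mO\mE^ex\ge\kappa\eta$, and $\mO^r\mE^ex\ge\kappa^r\xi$ for $r=1,2,3$.
\end{itemize}
\end{lemma}

\begin{proof}
The first equality in 1) is the definition of $\eta$. Since $\mE$ agrees with $\mE_0$ at $\xi$ and at $\eta$, we have $\mO^2\mE\eta=\kappa^{-1}\mO^2\mE_0\mO\mE_0\xi=\kappa^2\xi$.

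To prove 2) let $y=(5.5,\ 5,\ 5.5)$. By \eqref{eq:values} we have $\mE^2x\ge y$. The map $\mE$ at least doubles the smallest coordinate of a vector, so $\mE^ex\ge y$ for all $e\ge2$. Now
\begin{align*}
\mO y&=(8,\ 5.5,\ 5),&\kappa\eta&\le(4.5,\ 2.6,\ 3.4),\quad\kappa\xi\le(3.4,\ 2.8,\ 1.9),\\
\mO^2y&=(9.25,\ 8,\ 5.5),&\kappa^2\xi&\le(6.1,\ 5,\ 3.3),\\
\mO^3y&=(11.375,\ 9.25,\ 8),&\kappa^3\xi&\le(11,\ 9,\ 5.9),
\end{align*}
and the claim follows from the monotonicity of $\mO$.
\end{proof}

The same weights measure the growth of the endomorphism $\Phi$.

\begin{lemma}\label{le:Phi}
For all $g\in\Gamma$ and $j\ge0$ we have $|\sigma^j(g)|\le C2^j|g|$ and $|\Phi^j(g)|\le C\Lambda^j|g|$.
\end{lemma}

\begin{proof}
The elements $ab,ac,ad$ generate $\Gamma$, so it suffices to consider these three. By \eqref{eq:endo}, the maps $\sigma$ and $\zeta$ act on necklaces by the substitutions
$$
\begin{array}{lll}
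\sigma(ab)=ac\,ad,&\sigma(ac)=ac\,ab,\quad&\sigma(ad)=ac\,ac,\\
\zeta(ab)=ab\,ad\,ac,\quad&\zeta(ac)=ab\,ab,&\zeta(ad)=ac\,ac.
\end{array}
$$
Thus $\sigma$ doubles the number of pairs, which gives the first bound. Also, $\|\sigma(w)\|_x=\|w\|_{\mE_0x}$ and $\|\zeta(w)\|_x=2\|w\|_{\mO x}$ for every necklace $w$ and every $x$. Hence
$$\|\Phi(w)\|_\xi=8\|w\|_{\mO^2\mE_0\mO\mE_0\xi}=\Lambda\|w\|_\xi ,$$
which gives the second bound.
\end{proof}

\section{Period growth of the Grigorchuk group}

We first bound the orders of elements from above. Then we construct elements whose orders almost reach this bound.

\subsection{The upper bound}

\begin{proposition}\label{pr:upper}
For every nontrivial $g\in\Gamma$ we have $\ord(g)\le170\,|g|^\delta$.
\end{proposition}

\begin{proof}
Let $w_0$ be a cyclic reduction of a shortest word for $g$. As long as $w_i$ is a necklace, let $w_{i+1}$ be a child of $w_i$ of the largest order. By Lemma \ref{le:norm} with $x=(1,1,1)$, the number of pairs never increases along this sequence, and it is at least halved after an even necklace. By Lemma \ref{le:odd}, there are at most three odd necklaces in a row. So the sequence ends with a short word, whose order is at most $2$. If it contains $m$ odd necklaces, then
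$$\ord(g)\le2^{m+1}.$$

Call an index $i\ge 1$ {\em marked} if $w_i$ is an even necklace and $w_{i-1}$ is odd. If no index is marked, then $m\le3$ and we are done. For a marked $i$, Lemma \ref{le:odd} shows that $w_i\in B$ and that $w_i$ has type $b$ or $1$. Put $x(i)=\xi$ in the first case and $x(i)=\eta$ in the second, and let $N_i=\|w_i\|_{x(i)}$.

Let $i<i'$ be consecutive marked indices. The words $w_i,\ldots,w_{i'-1}$ are $e\ge1$ even necklaces followed by $r$ odd ones, where $1\le r\le3$. We claim that
\begin{equation}\label{eq:segment}
\mO^r\mE^ex(i)\ge\kappa^rx(i').
\end{equation}
There are three cases.

{\bf Case 1.} $e=1$ and $w_i$ has type $b$. By Lemma \ref{le:B}, the odd necklace $w_{i+1}$ has type $1$. By Lemma \ref{le:odd}, $r=1$ and $w_{i'}$ has type $1$. So \eqref{eq:segment} is the equality $\mO\mE\xi=\kappa\eta$.

{\bf Case 2.} $e=1$ and $w_i$ has type $1$. By Lemma \ref{le:B}, the odd necklace $w_{i+1}$ has type $c$. By Lemma \ref{le:odd}, $r=2$ and $w_{i'}$ has type $b$. So \eqref{eq:segment} is the equality $\mO^2\mE\eta=\kappa^2\xi$.

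{\bf Case 3.} $e\ge2$. By Lemma \ref{le:odd}, the word $w_{i'}$ can have type $1$ only if $r=1$. So \eqref{eq:segment} follows from Lemma \ref{le:weights}, item 2).

Applying Lemma \ref{le:norm} to each of the $e+r$ steps and using \eqref{eq:segment}, we get $\kappa^rN_{i'}\le N_i$. There are at most three odd necklaces before the first marked index and at most three after the last one. Every $w_i$ has at most $|g|/2$ pairs, so $1\le N_i\le1.25\,|g|$ for all marked $i$ by \eqref{eq:values}. Therefore $\kappa^{m-6}\le1.25\,|g|$. Since $\kappa^\delta=2$, we conclude that
$$\ord(g)\le2^7(1.25\,|g|)^\delta\le170\,|g|^\delta .\qedhere$$
\end{proof}

\subsection{A long cycle of copies of $K$}

Define sets $\CI_j$ of injective endomorphisms of $K$ by
$$\CI_0=\{\sigma_1^3\},\qquad
\CI_{j+1}=\{\sigma_1\sigma_q\sigma_1\sigma_r\sigma_s\,\iota\mid q,r,s\in\{0,1\},\ \iota\in\CI_j\}.$$
In other words, the members of $\CI_j$ are obtained from $\Phi^j\sigma^3$ by replacing each $\sigma$ with $\sigma_1$ and each $\zeta$ with $\sigma_0$ or $\sigma_1$.

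If $\iota(K)$ is supported below a vertex $v$, then $\sigma_1\iota(K)$ is supported below $1v$ and $\sigma_0\iota(K)$ is supported below $0(v\cdot a)$. By induction, $\CI_j$ has $8^j$ members, and their images are supported below $8^j$ distinct vertices of level $5j+3$. In particular, the images of distinct members of $\CI_j$ commute.

\begin{lemma}\label{le:shared}
For every $u\in\Gamma$ there is a permutation $\iota\mapsto\iota'$ of $\CI_j$ such that
$$\iota(k)^{\Phi^j\sigma^3(u)}=\iota'(k^u)\qquad\mbox{for all }\iota\in\CI_j,\ k\in K.$$
\end{lemma}

\begin{proof}
Suppose that a set $\CJ$ of endomorphisms of $K$ and an element $u'\in\Gamma$ satisfy $\iota(k)^{u'}=\iota'(k^u)$ for some permutation $\iota\mapsto\iota'$ of $\CJ$. By \eqref{eq:equivariant}, the same is true for the set $\sigma_1\CJ$ and the element $\sigma(u')$, and for the set $\sigma_0\CJ\cup\sigma_1\CJ$ and the element $\zeta(u')$. Start with $\CJ=\{\mathrm{id}\}$ and $u'=u$, and apply this once for each factor of $\Phi^j\sigma^3$.
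\end{proof}

We say that $h\in\Gamma$ {\em rotates} a finite set $\CJ$ of endomorphisms of $K$ if for each $\iota\in\CJ$ the map $k\mapsto\iota(k)^h$ belongs to $\CJ$, and the resulting permutation of $\CJ$ is a single cycle.

\begin{lemma}\label{le:rotate}
Suppose that $h$ rotates $\CJ$. Then the following hold:
\begin{itemize}
\item[1)] Every element of $\Gamma$ of the form $(h',h)$ rotates $\sigma_1\CJ$.
\item[2)] Let $f\in\Gamma$ satisfy $\iota(k)^f=\iota(k)^a$ for all $\iota\in\CJ$ and $k\in K$. Let $h_0=h$, $h_1=1$ or $h_0=1$, $h_1=h$. If $g=(f^{-1}h_0,h_1f)a$ lies in $\Gamma$, then it rotates $\sigma_0\CJ\cup\sigma_1\CJ$.
\item[3)] The condition on $f$ in 2) holds for $f=a$. It also holds for $f=ad$ if $\iota(K)\le\sigma_1(K)$ for all $\iota\in\CJ$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y=\iota(k)$ with $\iota\in\CJ$. Item 1) follows from $\sigma_1(y)^{(h',h)}=\sigma_1(y^h)$. In the situation of 2) we have
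$$\sigma_1(y)^g=(y^{h_1f},1)=\sigma_0(y^{h_1}),\qquad
\sigma_0(y)^g=(1,y^{af^{-1}h_0})=\sigma_1(y^{h_0}).$$
So $g$ exchanges $\sigma_0\CJ$ and $\sigma_1\CJ$, and $g^2$ permutes $\sigma_1\CJ$ in the same way as $h$ permutes $\CJ$. This proves 2). For 3), note that $ad=ada\cdot a$ and that $ada=(b,1)$ commutes with $\sigma_1(K)$.
\end{proof}

\begin{lemma}\label{le:template}
For every $j\ge0$ there is an element $g_j\in bK$ that rotates $\CI_j$ and has length at most $C^{j+1}$.
\end{lemma}

\begin{proof}
Let $g_0=\sigma^2(ada)$. It is conjugate to $\sigma^2(d)=b$, so it lies in $bK$. It commutes with $\sigma^3(K)$ because $ada$ commutes with $\sigma(K)$. Hence it rotates $\CI_0$.

We pass from $g_j$ to $g_{j+1}$ in five steps. Each step replaces the current element $h$ by the element in the second column of the following table.
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{|c|c|c|c|}
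\hline
\mbox{coset of }h&\mbox{new element}&\mbox{identity used}&\mbox{new coset}\\
\hline
bK&(da,\ h\,ad)\,a&(da,ac)=ada\cdot abab&adK\\
adK&(ah,\ a)\,a&(d,a)=aca&acK\\
acK&(ca,\ h)&(ca,ac)=abab&K\\
K&(da\,h,\ ad)\,a&(da,ad)=acac&cacK\\
cacK&(aca,\ h)&(aca,cac)=b\cdot abab&bK\\
\hline
\end{array}
$$
In each row, the pair in the second column is the pair in the third column multiplied by some $(k,k')$ with $k,k'\in K$. In the first row this holds because $b\,ad\equiv ac$ modulo $K$. By (G3), the new element belongs to $\Gamma$ and lies in the coset shown in the last column. In the fourth row we use $acaca\equiv cac$ modulo $K$.

The first, second and fourth steps have the form described in Lemma \ref{le:rotate}, item 2), with $f=ad$, $f=a$ and $f=ad$. The third and fifth steps have the form described in item 1). Before the first and the fourth steps, all the maps being rotated have leftmost factor $\sigma_1$, so item 3) allows the choice $f=ad$. Hence the resulting element $g_{j+1}\in bK$ rotates $\CI_{j+1}$.

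Finally, in each row $|k|,|k'|\le|h|+C$ and $(k,k')=\sigma(k)^a\sigma(k')$. So the new element has length at most $C(|h|+1)$, and the bound on $|g_j|$ follows.
\end{proof}

Fix $j\ge1$ and put $m=8^j$ and $\ell=5j+3$. The map $\iota_0=\sigma_1^{\ell}$ belongs to $\CI_j$, and $\iota_0(k)$ is supported below the vertex $1^\ell$ and has section $k$ there. By Lemma \ref{le:template} we can list $\CI_j$ as $\iota_0,\ldots,\iota_{m-1}$, where
$$\iota_i(k)=g_j^{-i}\,\iota_0(k)\,g_j^{i}.$$

\begin{lemma}\label{le:order}
Let $y_0,\ldots,y_{m-1}\in K$ and $z=\iota_0(y_0)\cdots\iota_{m-1}(y_{m-1})$. Then
$$\ord(zg_j)\ge m\cdot\ord(y_0y_1\cdots y_{m-1}).$$
\end{lemma}

\begin{proof}
Write $g=g_j$. Let $v_i$ be the vertex of level $\ell$ below which $\iota_i(K)$ is supported, so $v_0=1^\ell$. Since $g$ rotates $\CI_j$, we have $v_i\cdot g=v_{i+1}$, with indices taken modulo $m$. The element $z$ fixes level $\ell$. So the orbit of $v_0$ under $zg$ has length $m$, and $\ord(zg)=m\cdot\ord((zg)^m)$. Now
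$$(zg)^m=z\,(gzg^{-1})\cdots(g^{m-1}zg^{-(m-1)})\,g^m,$$
and every factor on the right fixes $v_0$. The element $g^izg^{-i}$ is the product of $g^i\iota_i(y_i)g^{-i}=\iota_0(y_i)$ and of elements supported below other vertices of level $\ell$. So its section at $v_0$ is $y_i$. The element $g^m$ commutes with $\iota_0(K)$, so its section at $v_0$ centralizes $K$ and is trivial. Thus the section of $(zg)^m$ at $v_0$ is $y_0y_1\cdots y_{m-1}$.
\end{proof}

\subsection{The lower bound}

For $j\ge1$ consider the set
$$S_j=\{\sigma^i(x)\mid 0\le i\le5j,\ x\in\{a,b,c,d\}\}\cup\{\Phi^j(a),\Phi^j(c),\Phi^j(d)\}.$$
It contains $a,b,c,d$, and each of its elements is its own inverse. Let $|g|_j$ be the length of $g\in\Gamma$ in the generators $S_j$. Clearly $|g|_j\le|g|$. It is essential that the constants below do not depend on $j$.

\begin{lemma}\label{le:S}
The following hold:
\begin{itemize}
\item[1)] Each $s\in S_j$ can be written as $s=u_s^{-1}x_su_s$, with $x_s\in\{a,b,c,d\}$ and $u_s\in\Gamma$, in such a way that $\sum_{s\in S_j}|u_s|\le C\Lambda^j$. In particular, $|g|\le C\Lambda^j|g|_j$ for all $g\in\Gamma$.
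\item[2)] $|\Phi^j(g)|_j\le2|g|$ for all $g\in\Gamma$.
\item[3)] $|\iota(k_x)|_j\le Cj$ for all $\iota\in\CI_j$ and for the four elements $k_x$ of Lemma \ref{le:kx}.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:endo}, for each $x\in\{a,b,c,d\}$ we have $\sigma(x)=y^u$ with $y\in\{b,c,d\}$ and $u\in\{1,a\}$. Hence $\sigma^i(x)$ is the conjugate of $\sigma^{i-1}(y)$ by $\sigma^{i-1}(u)$. By induction and Lemma \ref{le:Phi}, $\sigma^i(x)$ is the conjugate of a generator by an element of length at most $C2^i$.

Next, $\zeta$ takes each of $a,c,d$ to a conjugate of $a$, and $\sigma$ takes $a$ to a conjugate of $c$. So $\Phi(a)$, $\Phi(c)$ and $\Phi(d)$ are conjugates of $c$. The same induction shows that $\Phi^j(a)$, $\Phi^j(c)$ and $\Phi^j(d)$ are conjugates of $c$ by elements of length at most $C\Lambda^j$. Since $\sum_{i\le5j}2^i\le2\cdot32^j$ and $32<\Lambda$, we obtain 1).

To see 2), write $g$ as a word of length at most $2|g|$ in $a,c,d$ and apply $\Phi^j$.

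To prove 3), note that by \eqref{eq:sigma01} we have $\iota=f_0f_1\cdots f_{5j-1}\sigma^3$, where $f_i(k)=\sigma(k)^{t_i}$ and $t_i\in\{1,ac\}$. Therefore $\iota(k_x)$ is the conjugate of $\sigma^{5j}(\sigma^3(k_x))$ by the element
$$\sigma^{5j-1}(t_{5j-1})\cdots\sigma(t_1)\,t_0 .$$
In the generators $S_j$, the former has length at most $|\sigma^3(k_x)|\le C$ and the latter has length at most $10j$.
\end{proof}

The next statement is the main step of the construction.

\begin{proposition}\label{pr:step}
There is a constant $C_1\ge2$ with the following property. For every $j\ge1$ and every $h\in\Gamma$ there is $g\in\Gamma$ such that
$$\ord(g)\ge8^j\ord(h)\qquad\mbox{and}\qquad|g|_j\le C_1\rho^j|h|_j+C_1^j.$$
\end{proposition}

\begin{proof}
Let $m=8^j$ and $L=\lceil|h|_j/m\rceil$. Cut a shortest $S_j$-word for $h$ into $m$ pieces of at most $L$ letters each:
$$h=\prod_{i=0}^{m-1}(s_{i,1}s_{i,2}\cdots s_{i,L}),\qquad s_{i,t}\in S_j\cup\{1\}.$$
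For $s\in S_j$ take $x_s$ and $u_s$ from Lemma \ref{le:S} and put
$$\hat s=(k_{x_s})^{\sigma^3(u_s)}\in K.$$
Put also $\hat1=1$. The element $\sigma^3(u_s)$ fixes the vertex $111$ and has section $u_s$ there. So $\hat s$ fixes $111$ and has section $s$ there. Define
$$y_i=\hat s_{i,1}\cdots\hat s_{i,L},\qquad z=\iota_0(y_0)\cdots\iota_{m-1}(y_{m-1}),\qquad g=zg_j.$$
The product $y_0\cdots y_{m-1}$ fixes $111$ and has section $h$ there. By Lemma \ref{le:order}, $\ord(g)\ge m\ord(h)$.

It remains to estimate $|z|_j$. For $1\le t\le L$ and $s\in S_j$ let $I(t,s)=\{i\mid s_{i,t}=s\}$. The images of distinct maps $\iota_i$ commute, and for a fixed $t$ the sets $I(t,s)$ are disjoint. Therefore
$$z=\prod_{t=1}^L\ \prod_{s\in S_j}z_{t,s},\qquad\mbox{where}\quad z_{t,s}=\prod_{i\in I(t,s)}\iota_i(\hat s).$$
Apply Lemma \ref{le:shared} with $u=\sigma^3(u_s)$. It gives a set $I'(t,s)$ of indices, of the same size as $I(t,s)$, such that
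$$z_{t,s}=\Big(\prod_{i\in I'(t,s)}\iota_i(k_{x_s})\Big)^{\Phi^j\sigma^6(u_s)}.$$
The conjugating element is paid for once, however large the set $I(t,s)$ is. Indeed, by items 2) and 3) of Lemma \ref{le:S},
$$|z_{t,s}|_j\le4|\sigma^6(u_s)|+Cj\,|I(t,s)|\le C|u_s|+Cj\,|I(t,s)|.$$
Sum this over $s$ and $t$. By item 1) of Lemma \ref{le:S} and the inequality $j8^j\le\Lambda^j$, we get
$$|z|_j\le L\,(C\Lambda^j+Cjm)\le C\Lambda^j\Big(\frac{|h|_j}{8^j}+1\Big)=C\rho^j|h|_j+C\Lambda^j.$$
Since $|g|_j\le|z|_j+|g_j|$, the proposition now follows from the bound on $|g_j|$ in Lemma \ref{le:template}.
\end{proof}

\begin{theorem}\label{th:main}
Let $\rho$ be the positive root of $8t^3-45t^2-12t-4$ and let $\delta=3/\log_2\rho$. There is a constant $C$ such that the period growth of the Grigorchuk group $\Gamma$ satisfies
$$n^{\delta}e^{-C\sqrt{\log n}}\le p(n)\le170\,n^{\delta}$$
for all $n\ge2$. In particular,
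$$\lim_{n\to\infty}\frac{\log p(n)}{\log n}=\delta=1.1722\ldots,$$
and the limit is the same for every finite generating set of $\Gamma$.
\end{theorem}

\begin{proof}
The upper bound is Proposition \ref{pr:upper}.

For the lower bound, fix $j\ge1$. Starting from $h_0=1$, apply Proposition \ref{pr:step} repeatedly. This gives elements $h_t$, $t\ge0$, such that $\ord(h_t)\ge8^{jt}$ and
$$|h_t|_j\le C_1^j\sum_{i<t}(C_1\rho^j)^i\le C_1^j(C_1\rho^j)^t.$$
By Lemma \ref{le:S}, item 1), there is a constant $C_2\ge1$ such that $|h_t|\le C_2^j(C_1\rho^j)^t$ for all $j$ and $t$.

Let $n$ be large and put $j=\lceil\sqrt{\log n}\,\rceil$, so that $C_2^j\le n$. Let $t$ be the largest integer with $C_2^j(C_1\rho^j)^t\le n$. Then $|h_t|\le n$. Also $jt\log\rho\le\log n\le j^2$, so $t\le j$. By the maximality of $t$,
$$\rho^{jt}>\frac{n}{C_2^j\,C_1^{t+1}\rho^j}\ge ne^{-Cj}.$$
Therefore
$$p(n)\ge8^{jt}=(\rho^{jt})^\delta\ge n^\delta e^{-C\sqrt{\log n}}.$$
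Increasing $C$ takes care of the finitely many remaining values $n\ge2$.

A change of the generating set changes word lengths by at most a constant factor, so it does not affect the limit.
\end{proof}

\end{document}
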